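\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{claim}{Claim}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Embedded CMC Surfaces]{Smooth Compactness of Embedded Constant Mean Curvature Surfaces of Bounded Genus in Analytic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a closed, real-analytic Riemannian $3$-manifold, embedded boundaries with a fixed nonzero constant mean curvature and with bounded genus have uniformly bounded area and curvature, so that no neck can pinch along a sequence of them, and we show by example that this fails for smooth metrics.
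\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed, oriented Riemannian $3$-manifold and let $h>0$. By an \emph{$h$-surface} we mean a smooth, closed, embedded surface $M=\partial\Omega$ whose mean curvature vector is $-h\nu$, where $\nu$ is the unit normal pointing out of the region $\Omega$. (The unit sphere in $\RR^3$ has $h=2$.) If $M$ is disconnected, its genus is the sum of the genera of its components. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $N$ and its metric are real analytic. For every $h>0$ and every $\gamma$, there is a constant $C=C(N,h,\gamma)$ such that every $h$-surface $M$ of genus at most $\gamma$ satisfies
\[
  \area(M)\le C \qquad\text{and}\qquad \sup_M|A|\le C,
\]
where $A$ is the second fundamental form.

Every sequence of such surfaces has a subsequence that converges smoothly everywhere, with multiplicity one, to a closed immersed surface of constant mean curvature $h$. The limit is embedded except at points where two sheets touch with opposite normals.
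\end{theorem}

Nothing is assumed about the curvature of $N$, or about the area, index or nullity of $M$. Thus the theorem applies to the round $3$-sphere, to flat tori and to closed hyperbolic manifolds. In the first two cases, every closed, connected, embedded surface of constant mean curvature $h$ is an $h$-surface. (For tori, see \cite[\S3]{MT}.)

Choi and Schoen \cite{CS} proved the corresponding theorem for minimal surfaces in manifolds of positive Ricci curvature, and the preprint \cite{Es} treats small $h$ in such manifolds. For general $h$ there is a new difficulty: two sheets of a limit surface can touch, and the approximating surfaces might join them by a small neck. For that reason, the compactness theorems of Meeks and Tinaglia \cite{MT} (flat tori), Sun \cite{Sun} (positive Ricci curvature, bounded area), and Bourni, Sharp and Tinaglia \cite{BST} (bounded index and area) give smooth convergence only away from a finite set. Necks do pinch when $h$ varies along the sequence. Those papers leave open whether they can pinch when $h$ is fixed, and Sun asks more generally which self-touching surfaces arise by pinching. Theorem~\ref{main} says that, for fixed $h$ and an analytic metric, none do. This appears to be new for the round sphere and for every flat torus.

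One cannot let $h$ vary or replace ``analytic'' by ``smooth'': see Example~\ref{example}. For $h=0$, the area bound fails in every flat torus \cite{Tr}.

The reason behind the theorem is as follows. A neck of size $\tau$ pulls on two sheets with a force of order $\tau$, and it requires a gap of order $\tau\log(1/\tau)$ between them. That relation is familiar from gluing constructions such as \cite{Ka}. In an analytic metric, the response of the sheets to the force is governed by an analytic function of finitely many variables, and such a function cannot produce a logarithm. The work lies in proving this when the limit surface has arbitrary Jacobi fields and when several necks of different sizes collide. That is done in Sections~\ref{log-section} and~\ref{proof-section}.

The finite-dimensional reduction we use is the one in \cite{Si}. It has been applied near bubble trees of harmonic maps and $H$-systems in \cite{MRS} and \cite{Ru}. Lemma~\ref{log-lemma} is in the spirit of the results on characteristic exponents in \cite{KMP}. Theorems~\ref{area-theorem}--\ref{neck-theorem} are preparatory. They are versions of results in \cite{MT}, \cite{Sun} and \cite{BST}, and we prove them in the form that we need.

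\section{The Main Theorems}\label{main-section}

The first three theorems hold for every smooth metric. We use the monotonicity formula and Allard's theorem \cite{Al}. We also use the following standard estimate (compare \cite{CS}, \cite{Wh1}, \cite{Sun}). There are $\eps_0,r_0>0$, depending on $N$ and $h$, such that for intrinsic balls of radius $r\le r_0$ in a surface of constant mean curvature $h$,
\begin{equation}\label{eq:eps}
 \int_{\BB^M(x,r)}|A|^2<\eps_0 \quad\Longrightarrow\quad |A|\le 1/r \ \text{ on } \BB^M(x,r/2).
\end{equation}
By the Gauss equation and the Gauss--Bonnet formula, an $h$-surface of genus at most $\gamma$ satisfies
\begin{equation}\label{eq:GB}
  \int_M|A|^2\le C\area(M)+8\pi\gamma .
\end{equation}

\begin{theorem}[Area Theorem]\label{area-theorem}
The $h$-surfaces in $N$ of genus at most $\gamma$ have uniformly bounded area and uniformly bounded $\int|A|^2$.
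\end{theorem}

\begin{proof}
By \eqref{eq:GB}, only the area needs to be bounded. Suppose that $\area(M_i)\to\infty$.

Let $Y_i$ be the set of $x\in M_i$ for which the integral in \eqref{eq:eps} is at least $\eps_0$. A maximal $2r$-separated subset $P$ of $Y_i$ has at most $\eps_0^{-1}\int|A|^2$ points. Follow a geodesic from a point of $P$ up to the last time $\ell\le 2r$ at which it realizes the distance to $P$. The polar area element $J$ satisfies $J''=-\sec_{M_i}J$, so $J(t)\le t\,(1+\int_0^\ell|\sec_{M_i}|J)$. Integrating, we get
\[
 \area(Y_i)\le 2r^2\Big(2\pi\,\#P+\int_{M_i}|\sec_{M_i}|\Big)\le Cr^2(\area(M_i)+\gamma).
\]
Fix $r$ so small that $\area(Y_i)\le\frac12\area(M_i)$ for large $i$.

Each point of $M_i\setminus Y_i$ is the center of a disk in $M_i$ of fixed size and bounded curvature. By the pigeonhole principle, after passing to a subsequence, there is a coordinate cylinder in which $M_i$ contains at least $c\area(M_i)$ disjoint graphs over the base, with bounded slope and curvature and with $\nu$ pointing up. Hence there are two consecutive ones such that the open region $W_i$ between them satisfies
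\[
  \vol(W_i)\to0, \qquad \area(M_i\cap W_i)\le C .
\]
We may assume that these two graphs converge smoothly to the same disk $S$, and that the area measures of $M_i':=M_i\cap W_i$ converge to a measure $\mu$ on $S$.

Let $t$ be the signed distance from $S$, increasing upward. Let $\phi\ge0$ be supported near an interior point of $S$ and positive at that point. For vector fields $X$ supported in the cylinder,
\begin{equation}\label{eq:first-variation}
  \int_{M_i'}\Div_{M_i'}X=h\int_{M_i'}X\cdot\nu .
\end{equation}
Taking $X=t\phi\nabla t$ shows that $\int_{M_i'}\phi\,|\nabla^{M_i'}t|^2\to0$. Now take $X=\phi\nabla t$. Since $\Div_S\nabla t=h$, the left side of \eqref{eq:first-variation} tends to $h\int\phi\,d\mu\ge0$. In the cylinder, the boundary of $\Omega_i\cap W_i$ consists of $M_i'$ and the upper graph. So by the divergence theorem, the right side tends to $-h\int_S\phi<0$, a contradiction.
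\end{proof}

\begin{theorem}[Convergence Theorem]\label{convergence-theorem}
Let $M_i$ be $h$-surfaces of bounded genus. After passing to a subsequence, there are a closed immersed surface $\Sigma$ of constant mean curvature $h$ and a finite set $Z\subset N$ with the following properties.
\begin{enumerate}
\item Away from $Z$, the $M_i$ converge to $\Sigma$ smoothly with multiplicity one.
\item At most two sheets of $\Sigma$ pass through any point. If there are two, they touch without crossing and have opposite normals.
\item Two sheets pass through each $p\in Z$, and the supremum of $|A_{M_i}|$ over each neighborhood of $p$ tends to infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Area Theorem and \eqref{eq:eps}, we may assume that the curvatures are locally bounded away from a finite set $Z$ and that they blow up at each point of $Z$. Near a point outside $Z$, the surface $M_i$ consists of boundedly many ordered graphs. Their normals alternate, because $M_i$ is a boundary. If two of the limit graphs touch and have the same normal, then they coincide by the maximum principle. A graph between them with the opposite normal then coincides with both, which is impossible since $h\neq0$. This proves (1), and it proves (2) away from $Z$.

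Let $p\in Z$. The limit has finite total curvature, so $|A|\dist(\cdot,p)\to0$ at $p$ by \eqref{eq:eps} and the standard estimates for derivatives of $A$. By monotonicity, dilations about $p$ subconverge to cones. Those cones are flat, and their sheets do not cross, so each is a plane with multiplicity. Since the sheets are ordered, the limit surface near $p$ is a finite union of punctured disks, each of which is, at every small scale, a graph of small slope over an annulus in a plane through $p$. By Theorem~\ref{annulus}, each extends smoothly across $p$. The argument above now gives (2) at $p$. If only one sheet passed through $p$, the convergence would be smooth there by Allard's theorem. This proves (3).
\end{proof}

Near $p\in Z$ we use coordinates $x=(y,x_3)\in\RR^2\times\RR$ in which $p=0$, the metric is Euclidean at $p$, and the two sheets are horizontal at $p$. From now on we usually omit the index $i$ from points and scales.

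\begin{theorem}[Neck Theorem]\label{neck-theorem}
Let $p\in Z$. After passing to a further subsequence, there is a finite, nonempty family of sequences $x_j\to p$ and $\rho_j\to0$ such that:
\begin{enumerate}
\item $(M_i-x_j)/\rho_j$ converges smoothly, with multiplicity one, to the catenoid $|y|=\cosh x_3$;
\item for $j\ne l$, we have $\rho_j/|x_j-x_l|\to0$, and the direction of $x_j-x_l$ becomes horizontal;
\item if, along a subsequence, $q_i\in M_i$ tends to $p$ and $|q_i-x_j|/\rho_j\to\infty$ for every $j$, then $\Tan(M_i,q_i)$ becomes horizontal.
\end{enumerate}
\end{theorem}

For minimal surfaces, the fact that the ends of a blow-up are parallel to the limit surface is White's No-Tilt Theorem \cite{Wh2}.

\begin{proof}
Consider any blow-up $(M_i-x)/\rho$ with $x\to p$ and $\rho\to0$. It subconverges, smoothly away from a finite set, to an embedded minimal surface of finite total curvature, possibly with multiplicity. Isolated singularities of such a surface are removable \cite[Appendix]{Wh2}. By monotonicity, its density at infinity is at most $2$. The only complete, connected, embedded minimal surfaces of finite total curvature with at most two ends are planes and catenoids \cite{Sc}. So the limit is a catenoid of multiplicity one, or it consists of at most two planes, counted with multiplicity. By Allard's theorem, the convergence is smooth everywhere unless the limit is a double plane.

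Call $(x,\rho)$ a \emph{neck} if the limit is a catenoid with center $0$ and waist radius $1$. Rescaling about points of almost maximal curvature produces a neck near any point where curvature blows up. Among all subsequences, choose one carrying the largest possible number of necks $(x_j,\rho_j)$ with $(\rho_j+\rho_l)/|x_j-x_l|\to0$ for $j\ne l$. That number is finite, since $\int|A|^2$ is bounded. If $(x,\rho)$ is any other neck, then along a subsequence $|x-x_j|=O(\rho+\rho_j)$ for some $j$. Because the convergence to catenoids is smooth, $\rho$ and $\rho_j$ are then comparable. This has the following consequence.
\begin{quote}
$(*)$ If $\sigma\to0$ and $\sigma/\rho_j\to\infty$, then $(M_i-x_j)/\sigma$ subconverges to a double plane through $0$, smoothly away from the limits of the points $(x_l-x_j)/\sigma$.
\end{quote}

We show that these planes are horizontal. Fix $j$. We may assume there are scales $1=\sigma_0\gg\sigma_1\gg\dots\gg\sigma_{m+1}=\rho_j$ such that each distance $|x_l-x_j|$, $l\ne j$, is comparable to one of $\sigma_1,\dots,\sigma_m$. Let $\delta>0$. By $(*)$, if $R$ is large, then for all large $i$ the part of $M_i$ in each region
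\[
  R\sigma_{k+1}\le|x-x_j|\le\sigma_k/R
\]
consists of two annuli that are $\delta$-flat in the sense of the Appendix. (To make the metric Euclidean at $x_j$, use a linear change of coordinates tending to the identity.) By Theorem~\ref{annulus}, the tangent plane varies by at most $C(\delta+R^{-\alpha})$ along each annulus. For $1\le k\le m$, the tangent planes at radii $\sigma_k/R$ and $R\sigma_k$ have the same limit, by $(*)$. At radius $1/R$ they are within $C/R$ of horizontal. Letting $\delta\to0$ and $R\to\infty$, we see that all the planes in $(*)$, and the ends of the $j$-th catenoid, are horizontal.

This proves (1). For (2), apply $(*)$ with $\sigma=|x_j-x_l|$. For (3), apply $(*)$ with $x_j$ the center nearest to $q_i$ and with $\sigma=|q_i-x_j|$.
\end{proof}

\begin{theorem}[No-Pinching Theorem]\label{no-pinching}
If the metric is real analytic, then the set $Z$ in the Convergence Theorem~\ref{convergence-theorem} is empty.
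\end{theorem}

Sections~\ref{log-section} and~\ref{proof-section} contain the proof. Theorem~\ref{main} follows at once from Theorems~\ref{area-theorem}, \ref{convergence-theorem} and~\ref{no-pinching}.

\begin{corollary}
Under the hypotheses of Theorem~\ref{main}, the $h$-surfaces $M=\partial\Omega$ of genus at most $\gamma$ have bounded Morse index, and $\area(M)-h\vol(\Omega)$ takes only finitely many values on them.
\end{corollary}

\begin{proof}
Along a smoothly convergent sequence the index is bounded. By the \L ojasiewicz--Simon inequality \cite{Si}, all critical points of $\area-h\vol$ that are sufficiently near the limit have the same critical value.
\end{proof}

\begin{example}\label{example}
Let $N=\RR^3/(4\mathbf Z\times4\mathbf Z\times2\mathbf Z)$. Unduloids of period $2$ about the $x_3$-axis give embedded tori whose necks pinch as their mean curvatures tend to $2$. So $C(N,h,1)$ is not locally bounded in $h$.

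There are also smooth metrics on $N$, arbitrarily near the flat one, for which the $2$-surfaces of genus one have unbounded curvature. Let $S_t\subset N$ be the image of the unit sphere centered at $(0,0,t)$, and let $\Gamma_t$ be its circle of latitude $45^\circ$. If $t$ and $t'$ are distinct points of $[0,\frac12]$, then $\Gamma_t$ is disjoint from $S_{t'}$. Put $t_k=2^{-k}$, and choose disjoint tubular neighborhoods $U_k$ of the circles $\Gamma_{t_k}$, so thin that $S_{t_k}$ has positive distance from $\bigcup_{l\ne k}U_l$.

Take slightly more than one period of an unduloid with $h=2$ and a very small neck, placed near $S_{t_k}$, and splice its two ends together in $U_k$ with a cutoff function. The result is an embedded torus $M_k$ that misses the other $U_l$. Its mean curvature $H_k$ equals $2$ outside a compact subset of $U_k$, and $H_k-2$ is as small as we like in $C^\infty$. Choose $f_k$ supported in $U_k$, with $f_k=0$ and $2\partial_\nu f_k=2-H_k$ on $M_k$. If the necks shrink fast enough, then $f=\sum f_k$ is smooth and small. After we multiply the metric by $e^{2f}$, every $M_k$ is a $2$-surface.
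\end{example}

\section{The Logarithm Lemma}\label{log-section}

In the application of the next lemma, $a$ will list the forces exerted by the necks, $\partial_aG$ the gaps that they span, and the $\ell_\mu z$ their relative positions.

\begin{lemma}[Logarithm Lemma]\label{log-lemma}
Let $G(z,a)$ be real analytic near the origin of $\RR^m\times\RR^J$, let $\ell_1,\dots,\ell_k$ be linear maps from $\RR^m$ to Euclidean spaces, and let $C\ge1$. There is no sequence $(z,a)\to0$, with $a\ne0$ and all $\ell_\mu z\ne0$, along which
\begin{gather}
  a\cdot\partial_aG\ge\frac{\tau^2K}{C},\qquad |\partial_aG|\le C\tau K, \label{eq:L1}\\
  |\partial_zG\cdot v|\le C\tau^2\Big(K|v|+\sum_\mu\frac{|\ell_\mu v|}{|\ell_\mu z|}\Big)\quad\text{for all $v\in\RR^m$},\label{eq:L2}
\end{gather}
where $\tau=|a|$ and $K=\log(1/\tau)$.
\end{lemma}

We will use globally subanalytic sets and functions, which we call \emph{definable}. They include the restrictions of analytic functions to compact boxes, they are closed under first-order definitions, and a definable family of nonempty sets has a definable selection \cite{DM}. A \emph{horn} is a set of the form
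\[
  \{(\tau,\kappa):0<\kappa<\eps,\ 0<\tau<\kappa^n\}.
\]
The preparation theorem \cite{LR}, together with Puiseux expansions of definable functions of one variable, gives the following fact. On a sufficiently small horn, a definable function $f(\tau,\kappa)$ either vanishes identically or has the form
\begin{equation}\label{eq:prepared}
  f=\tau^\alpha\kappa^\beta\,U\big(\kappa^{1/q},(\tau/\kappa^{n})^{1/q}\big),
\end{equation}
where $\alpha,\beta$ are rational, $n,q$ are positive integers, and $U$ is analytic near $0$ with $U(0)\neq0$. By shrinking the horn, we can arrange that both arguments of $U$ tend to $0$ with $\kappa$.

Let $\mathcal D$ denote either $\tau\partial_\tau$ or $\kappa\partial_\kappa$. We need three consequences.
\begin{enumerate}
\item[(i)] A definable subset of the plane that meets every horn contains a horn.
\item[(ii)] If $f$ is definable, then $|\mathcal Df|\le C_f|f|$ on some horn.
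\item[(iii)] If $f$ is also bounded, then on some horn $\mathcal Df\to0$ uniformly as $\kappa\to0$.
\end{enumerate}
For (i), apply \eqref{eq:prepared} to the indicator function. For (ii), differentiate \eqref{eq:prepared}. For (iii), note that either $\alpha=\beta=0$, in which case the assertion is clear, or else $f\to0$ on a smaller horn, in which case (ii) applies.

\begin{proof}[Proof of the Logarithm Lemma]
Suppose there is such a sequence. Fix a compact box about the origin on a neighborhood of which $G$ is analytic. Consider the set of pairs $(\tau,\kappa)$ of positive numbers for which some $(z,a)$ in the box, with $|a|=\tau$ and all $\ell_\mu z\ne0$, satisfies \eqref{eq:L1} and \eqref{eq:L2} with $K=1/\kappa$. This set is definable. It contains points $(e^{-1/\kappa},\kappa)$ with $\kappa$ arbitrarily small, so it meets every horn. By (i), it contains a horn.

On that horn, choose such points $z(\tau,\kappa)$ and $a=\tau e(\tau,\kappa)$ definably, where $|e|=1$. By (ii) and (iii), applied to components, on a smaller horn we have
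\[
  \mathcal Dz=o(1),\qquad \mathcal De=o(1),\qquad |\ell_\mu\mathcal Dz|=O(|\ell_\mu z|)
\]
as $\kappa\to0$. Put $g(\tau,\kappa)=G(z,\tau e)$. The chain rule, \eqref{eq:L1} and \eqref{eq:L2} give
\[
  \tau\partial_\tau g=a\cdot\partial_aG+o(\tau^2/\kappa),\qquad \kappa\partial_\kappa g=o(\tau^2/\kappa).
\]
In particular, for small $\kappa$,
\begin{equation}\label{eq:g-tau}
  \frac{\tau}{2C\kappa}\le\partial_\tau g\le\frac{2C\tau}{\kappa}.
\end{equation}

Let $\lambda=8C^2$ and $\tau=e^{-1/\kappa}$. For small $\kappa$, the rectangle $[\tau,2\tau]\times[\kappa,\lambda\kappa]$ lies in the horn. Consider
\[
  \Delta=g(2\tau,\kappa)-g(\tau,\kappa)-g(2\tau,\lambda\kappa)+g(\tau,\lambda\kappa).
\]
Integrating in the first variable and using \eqref{eq:g-tau}, we find
\[
  \Delta\ge\frac{3\tau^2}{2\kappa}\Big(\frac1{2C}-\frac{2C}{\lambda}\Big)=\frac{3\tau^2}{8C\kappa}.
\]
Integrating in the second variable, we find $\Delta=o(\tau^2/\kappa)$. This is a contradiction.
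\end{proof}

\section{Proof of the No-Pinching Theorem}\label{proof-section}

Suppose that $Z\neq\emptyset$. We will construct a function $G$ and a sequence that contradict the Logarithm Lemma.

\subsection*{The reduced functional}

For each $p\in Z$, take the coordinates of Section~\ref{main-section} to be analytic. Choose a small cylinder about $p$, with base a disk $D\subset\RR^2$ centered at $0$, in which $\Sigma$ consists of two graphs $f^+\ge f^-$. The cylinders for different points should have disjoint closures. We identify the two graphs with copies $D^+$ and $D^-$ of $D$, and we give $\Sigma$ a background metric that is Euclidean on all these disks.

Since $f^+-f^-$ has a minimum at $0$ and $h>0$, the normal $\nu$ points down on $D^+$ and up on $D^-$. Let $b=-f^+$ on $D^+$ and $b=f^-$ on $D^-$. For a function $\phi$ on $D^+\cup D^-$ and for $y\in D$, let $[\phi](y)$ be the sum of the values of $\phi$ at the two points over $y$.

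Choose a smooth map $\Phi:\Sigma\times(-\eps,\eps)\to N$ such that $\Phi(\cdot,0)$ is the given immersion, $\partial_t\Phi\cdot\nu>0$ at $t=0$, $\Phi$ extends holomorphically in $t$ to a fixed disk, and
\[
  \Phi(y,t)=(y,\mp(b(y)+t))\quad\text{on $D^\pm$}.
\]
For instance, compose the flows of finitely many locally defined analytic vector fields for times $\chi_k(x)t$, where $\{\chi_k\}$ is a partition of unity on $\Sigma$. The \emph{graph} of a function $u$ on $\Sigma$ is the immersion $x\mapsto\Phi(x,u(x))$. The vertical gap between its two sheets over $y\in D$ is $-[b+u](y)$.

Let $\EE(u)$ be the area of the graph of $u$ minus $h$ times the signed volume between $\Sigma$ and the graph. Then
\[
  \EE(u)=\int_\Sigma F(x,u,\nabla u),
\]
where $F$ is smooth in $x$, holomorphic in the other variables near $0$, and uniformly convex in $\nabla u$ there. We have $\EE'(0)=0$. The operator $L=\EE''(0)$ is elliptic and self-adjoint. Let $n$ be the dimension of its kernel. By unique continuation, there are smooth functions $k_1,\dots,k_n$, \emph{vanishing on all the disks $D^\pm$}, such that $u\mapsto(\int uk_l)_l$ maps $\ker L$ isomorphically onto $\RR^n$. It follows that
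\begin{equation}\label{eq:iso}
  (w,c)\mapsto Lw+\sum c_lk_l,\qquad\text{restricted to }\int wk_1=\dots=\int wk_n=0,
\end{equation}
is an isomorphism in the usual H\"older and Sobolev spaces. (It has index zero. If the image of $(w,c)$ vanishes, pairing with $\ker L$ gives $c=0$, and then $w=0$.)

By the analytic implicit function theorem, for small $s\in\RR^n$ there is a unique small $u_s\in C^{3,\alpha}$ with $\int u_sk_l=s_l$ and with $\EE'(u_s)$ in the span of the $k_l$. It depends analytically on $s$. If $E(s)=\EE(u_s)$, then
\begin{equation}\label{eq:reduced}
  \EE'(u_s)=\sum_l\partial_lE(s)\,k_l .
\end{equation}

For each $p\in Z$, let $d_p(s,y)=-[b+u_s](y)$ be the gap function in the cylinder about $p$. It is jointly analytic near $(0,0)$. To see this, we use the parameter trick of \cite{An}. Let $\psi_q(y)=y+\chi(y)q$, where $\chi$ is a cutoff function in $D$ with $\chi(0)=1$. On $D^\pm$, replace $\Phi$ by $(\psi_q(y),\mp(b(y)+t))$. The new functional is analytic in $(q,u)$, so the corresponding solutions $u_{s,q}$ are analytic in $(s,q)$. The $k_l$ vanish where the parametrization was changed, so uniqueness gives $b+u_{s,q}=(b+u_s)\circ\psi_q$ on $D^\pm$. Now evaluate at $y=0$.

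Number the necks at all the points of $Z$ by $j=1,\dots,J$, and let $p(j)\in Z$ be the limit of the $j$-th neck. Define the analytic function
\[
  G(s,y_1,\dots,y_J,a)=E(s)+\sum_ja_j\,d_{p(j)}(s,y_j).
\]
We put $z=(s,y_1,\dots,y_J)$, and we let the $\ell_\mu z$ be the differences $y_j-y_l$ with $j<l$ and $p(j)=p(l)$.

\subsection*{Removing the necks}

Let $\delta>0$ be a small constant, to be fixed in Claim~\ref{claim-w}. Let $y_j$ be the horizontal part of the center $x_j$ of the $j$-th neck. For a large constant $R$, put $r_j=R\rho_j$, and let $D_j\subset D$ be the disk with center $y_j$ and radius $r_j$. We call its two copies $D_j^\pm$ \emph{holes}. By the Neck Theorem,
\begin{equation}\label{eq:separated}
  r_j=o(|y_j-y_l|)\quad\text{if $l\neq j$ and $p(l)=p(j)$}.
\end{equation}

By the same theorem, if $R$ is large, then for large $i$ the part of $M_i$ in the cylinder over $D\setminus\bigcup\frac12D_j$ projects as a covering. It has two sheets near $\partial D$ and it is embedded, so it consists of two graphs. Over $2D_j$, the surface $M_i$ is a nearly catenoidal annulus of area $O(r_j^2)$. Thus, apart from the necks, $M_i$ is the graph of a function $u$ on $\Sigma\setminus\bigcup\frac12D_j^\pm$. We have $\sup|u|\to0$, and $|\nabla u|\le\delta$ if $R$ is large enough.

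On each annulus $D_j^\pm\setminus\frac12D_j^\pm$, use a cutoff function to interpolate between $b+u$ and its average there. This gives a smooth function $\tilde u$ on all of $\Sigma$, equal to $u$ outside the holes, such that
\begin{equation}\label{eq:filled}
 |\nabla\tilde u|\le C_0\delta,\qquad |\nabla^2\tilde u|\le C/r_j\ \text{ on $D_j^\pm$},\qquad [b+\tilde u](y_j)=O(r_j).
\end{equation}
Here $C_0$ is an absolute constant. Other constants may depend on $\delta$ and $R$, but not on $i$. The function $T=\EE'(\tilde u)$ vanishes outside the holes, and $|T|\le C/r_j$ on $D_j^\pm$. We write $T(\phi)=\int T\phi$, and we set
\[
  a_j=\int_{D_j^-}T,\qquad s_l=\int\tilde u\,k_l,\qquad w=\tilde u-u_s,\qquad \tau=|a|,\qquad K=\log\frac1\tau .
\]
Then $(z,a)\to0$. Also $\int wk_l=0$ for all $l$, so by \eqref{eq:reduced},
\begin{equation}\label{eq:orthogonal}
  \EE'(u_{s'})\,w=0\quad\text{for every small $s'$}.
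\end{equation}

\begin{claim}\label{claim-forces}
We have $a_j=(2\pi+o(1))\rho_j$. In particular, $\tau$ is comparable to $\max r_j$. For every function $\phi$ on $\Sigma$ and every $v\in\RR^2$,
\begin{gather}
  T(\phi)=\sum_ja_j[\phi](y_j)+O\big(\tau^2\|\phi\|_{C^1(\mathrm{holes})}\big),\label{eq:point-forces}\\
  \int_{D_j^+\cup D_j^-}T\;v\cdot\nabla(b+\tilde u)=O(r_j^2|v|).\label{eq:horizontal}
\end{gather}
\end{claim}

\begin{proof}
Since $T=F_u-\Div F_{\nabla u}$ and the metric is Euclidean at $p$,
\[
  a_j=-\int_{\partial D_j^-}\frac{\partial_r(b+u)}{\sqrt{1+|\nabla(b+u)|^2}}+o(r_j).
\]
By the convergence to the catenoid, the right side is $(2\pi+o(1))\rho_j$.

Let $X$ be a vector field on $N$ that equals the constant vector $(v,c)$ near the parts of $M_i$ and of the graph of $\tilde u$ over $D_j$, and that vanishes at the other necks. The first variation $\int(\Div_MX-hX\cdot\nu)$ vanishes for $M=M_i$. On the support of $X$, the graph of $\tilde u$ differs from $M_i$ only over $D_j$. There both surfaces have area $O(r_j^2)$, and the integrand is $O(|v|+|c|)$. Hence the first variation of the graph of $\tilde u$ is $O(r_j^2(|v|+|c|))$. But that first variation equals
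\[
  c\int_{D_j^-}T-c\int_{D_j^+}T-\int_{D_j^+\cup D_j^-}T\;v\cdot\nabla(b+\tilde u).
\]
Taking $c=0$ gives \eqref{eq:horizontal}. Taking $v=0$ gives $\int_{D_j^+}T=a_j+O(r_j^2)$. Together with $|T|\le C/r_j$, this implies \eqref{eq:point-forces}.
\end{proof}

For $y\in D^\pm$, let $\varrho(y)$ be the distance from $y$ to the nearest of the points $y_j$ in the same cylinder.

\begin{claim}\label{claim-w}
If $\delta$ is small enough, then
\begin{gather}
  \int w^2\le C\tau^2,\qquad \int|\nabla w|^2\le C\tau^2K,\qquad \sup|w|\le C\tau K,\label{eq:w}\\
  |\nabla w|\le C\tau/\varrho\quad\text{on }\ \tfrac12D^\pm\setminus\textstyle\bigcup2D_j^\pm.\label{eq:pointwise}
\end{gather}
\end{claim}

\begin{proof}
By \eqref{eq:reduced}, $\EE'(\tilde u)-\EE'(u_s)=T-\sum\partial_lE\,k_l$. We can write this as
\[
  Lw+\sum\partial_lE\,k_l=T+f_0+\Div f,\qquad |f_0|+|f|\le C_1\delta\,(|w|+|\nabla w|),
\]
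where $C_1$ does not depend on $\delta$ or $R$.

Let $\|\cdot\|_*$ denote the weak $L^2$ norm. The gradient of the Green's function of the Laplacian on $\Sigma$ is bounded in that norm. Hence $T=t_0+\Div t$, where $t_0$ is locally constant and
\[
  \|t_0\|_*+\|t\|_*\le C\|T\|_{L^1}\le C\tau .
\]
The inverse of \eqref{eq:iso} is bounded from $W^{-1,q}$ to $W^{1,q}\times\RR^n$ for $1<q<\infty$. By real interpolation,
\[
  \|w\|_*+\|\nabla w\|_*\le C\tau+C_2\delta\,(\|w\|_*+\|\nabla w\|_*),
\]
where $C_2$ does not depend on $\delta$ or $R$. We fix $\delta$ so that $C_2\delta\le\frac12$ and $C_0\delta\le\frac12$. Then
\begin{equation}\label{eq:weak}
  \|w\|_*+\|\nabla w\|_*\le C\tau .
\end{equation}

The first inequality in \eqref{eq:w} follows from the embedding $W^{1,1}\subset L^2$. Since $|\nabla w|\le1$, the decreasing rearrangement of $|\nabla w|$ is at most $\min(1,C\tau/\sqrt\sigma)$ at $\sigma$. Integrating its square gives the second inequality. The third follows from
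\[
  |w(x)|\le C\|w\|_{L^1}+C\int\frac{|\nabla w|}{\dist(x,\cdot)}
  \le C\tau+C\int_0^{|\Sigma|}\min\Big(1,\frac{\tau}{\sqrt\sigma}\Big)\frac{d\sigma}{\sqrt\sigma}.
\]

Finally, let $y$ be as in \eqref{eq:pointwise}. The disk $B$ of radius $\varrho(y)/4$ about $y$ lies in $D^\pm$ and misses the holes. On $B$, both $\tilde u$ and $u_s$ solve $\EE'=0$ and have bounded gradient. So on $\frac12B$, their difference $w$ solves a linear, uniformly elliptic equation in divergence form whose coefficients are bounded and have Lipschitz constant $C/\varrho(y)$. The Schauder estimate, applied to $w$ minus its average, bounds $|\nabla w(y)|$ by a constant times the average of $|w|+|\nabla w|$ over $B$. By \eqref{eq:weak}, that average is at most $C\tau/\varrho(y)$.
\end{proof}

\subsection*{The inequalities for $G$}

\begin{claim}\label{claim-a}
The inequalities \eqref{eq:L1} hold.
\end{claim}

\begin{proof}
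By \eqref{eq:filled},
\[
  \partial_{a_j}G=-[b+u_s](y_j)=[w](y_j)+O(r_j).
\]
So $|\partial_aG|\le C\tau K$ by \eqref{eq:w}, and $a\cdot\partial_aG=T(w)+O(\tau^2)$ by \eqref{eq:point-forces}. By \eqref{eq:orthogonal} and the convexity of $F$,
\[
  T(w)=(\EE'(\tilde u)-\EE'(u_s))\,w\ge c\int|\nabla w|^2-C\int w^2 .
\]
Since $\int w^2\le C\tau^2$ and $K\to\infty$, it remains to show that $\|w\|_{H^1}^2\ge c\tau^2K$.

Choose $j$ so that $r_j$ is largest. On the disk $D^-$ containing $D_j^-$, let $\phi$ equal $1$ where $|y-y_j|\le r_j$, equal $0$ where $|y-y_j|\ge\sqrt{r_j}$, and be linear in $\log|y-y_j|$ in between. Extend it by zero. Then $\|\phi\|_{H^1}^2\le C/K$. On any other hole $D_l^-$ we have $r_l|\nabla\phi|=o(1)$ by \eqref{eq:separated}. That hole therefore contributes $a_l\phi(y_l)+o(r_l)$ to $T(\phi)$. All the $a_l$ are positive, so
\[
  T(\phi)\ge a_j-o(\tau)\ge c\tau .
\]
On the other hand, $\EE'(u_s)$ vanishes on $D^-$, so
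\[
  T(\phi)=(\EE'(\tilde u)-\EE'(u_s))\,\phi\le C\|w\|_{H^1}\|\phi\|_{H^1}\le C\|w\|_{H^1}/\sqrt K .
\]
These two inequalities give the required lower bound.
\end{proof}

\begin{claim}\label{claim-s}
$|\partial_sG|\le C\tau^2K$.
\end{claim}

\begin{proof}
Let $\phi=\partial u_s/\partial s_l$. By \eqref{eq:point-forces},
\[
  \partial_{s_l}G=\partial_lE-\sum_ja_j[\phi](y_j)=\partial_lE-T(\phi)+O(\tau^2).
\]
By Taylor's theorem,
\[
  T(\phi)=\EE'(u_s)\phi+\EE''(u_s)(\phi,w)+O(\|w\|_{H^1}^2).
\]
The first term on the right is $\partial_lE$. The second vanishes, as one sees by differentiating \eqref{eq:orthogonal} with respect to $s'$. The third is $O(\tau^2K)$ by \eqref{eq:w}.
\end{proof}

\begin{claim}\label{claim-y}
For $v=(v_1,\dots,v_J)\in(\RR^2)^J$, let $\Lip(v)=\sum|v_j-v_l|/|y_j-y_l|$, where the sum is over $j<l$ with $p(j)=p(l)$. Then
\[
  |\partial_yG\cdot v|\le C\tau^2\big(K|v|+\Lip(v)\big).
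\]
\end{claim}

\begin{proof}
We can treat one cylinder at a time. Suppose its necks are numbered $1,\dots,m$, and put $\Lambda=|v|+\Lip(v)$. We first construct a vector field $\xi$, supported in $\frac12D$, such that
\begin{equation}\label{eq:xi}
  \xi=v_j\ \text{ on $2D_j$},\qquad |\xi|\le|v|,\qquad|\nabla\xi|\le C\Lambda,\qquad\int\frac{|\nabla\xi|}{\varrho^2}\le C\Lambda .
\end{equation}

Start with $\xi_1=\chi v_1$, where $\chi$ is a fixed cutoff function equal to $1$ near $0$. Suppose that $\xi_{j-1}$ has the properties \eqref{eq:xi} for the first $j-1$ points, with $\varrho$ the distance to those points. Let $\lambda=\min_{l<j}|y_j-y_l|$. Let $\chi_j$ be a standard cutoff function equal to $1$ on $\BB(y_j,\lambda/4)$ and supported in $\BB(y_j,\lambda/2)$, and put
\[
  \xi_j=(1-\chi_j)\xi_{j-1}+\chi_jv_j .
\]
The first property in \eqref{eq:xi} persists by \eqref{eq:separated}, and the second by convexity. On $\BB(y_j,\lambda/2)$ we have $|\xi_{j-1}-v_j|\le C\Lambda\lambda$, which gives the third. For the fourth, note that $\nabla\xi_j=0$ on $\BB(y_j,\lambda/4)$, and that outside that disk, adding the point $y_j$ decreases $\varrho$ by a factor of at most $5$. On the annulus where $\chi_j$ is not constant, $\varrho\ge\lambda/4$, so that annulus contributes at most $C\Lambda$. Thus $\xi=\xi_m$ satisfies \eqref{eq:xi}.

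We use the same field $\xi$ on $D^+$ and on $D^-$. By \eqref{eq:point-forces} and then \eqref{eq:horizontal},
\begin{align*}
  \partial_yG\cdot v&=-\sum_ja_j\,[v_j\cdot\nabla(b+u_s)](y_j)\\
  &=-T\big(\xi\cdot\nabla(b+u_s)\big)+O(\tau^2|v|)
   =T(\xi\cdot\nabla w)+O(\tau^2|v|).
\end{align*}
Let $Q(y,\omega,\eta)$ be $F(y,u_s+\omega,\nabla u_s+\eta)$ minus its first-order Taylor polynomial in $(\omega,\eta)$. In the relevant range,
\[
  |Q|+|Q_y|\le C(\omega^2+|\eta|^2),\qquad |Q_\eta|\le C(|\omega|+|\eta|).
\]
Evaluate $Q$ and its derivatives at $(y,w,\nabla w)$. Since $\EE'(u_s)$ vanishes on $D^\pm$, an integration by parts gives
\begin{align*}
  T(\xi\cdot\nabla w)&=\int Q_\omega\,\xi\cdot\nabla w+Q_\eta\cdot\nabla(\xi\cdot\nabla w)\\
  &=\int\sum_{k,l}Q_{\eta_k}\,\partial_k\xi^l\,\partial_lw-Q\Div\xi-Q_y\cdot\xi .
\end{align*}
Therefore, by \eqref{eq:w}, \eqref{eq:pointwise} and \eqref{eq:xi},
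\[
  |T(\xi\cdot\nabla w)|\le C\int(|\xi|+|\nabla\xi|)(w^2+|\nabla w|^2)\le C\tau^2(K|v|+\Lambda).\qedhere
\]
\end{proof}

Claims~\ref{claim-s} and~\ref{claim-y} together give \eqref{eq:L2}, and Claim~\ref{claim-a} gives \eqref{eq:L1}. This contradicts the Logarithm Lemma~\ref{log-lemma}. Hence $Z$ is empty, and the No-Pinching Theorem is proved. \qed

\section{Appendix}

Fix a bounded set of mean curvatures and a $C^\infty$-compact family of metrics on the unit ball of $\RR^3$ that are Euclidean at the origin. Let $S$ be an annulus of constant mean curvature in $\{a\le|x|\le b\}$ that meets each sphere $|x|=r$ in a simple closed curve. For $2a\le r\le b/2$, put
\[
 e(r)=\min_P\ \sup_{x\in S,\ r/2\le|x|\le2r}\Big(\frac{\dist(x,P)}{|x|}+\angle(\Tan(S,x),P)\Big),
\]
where $P$ ranges over the planes through the origin. We say that $S$ is \emph{$\delta$-flat} if $b\ge4a$ and $e\le\delta$. We allow $a=0$, in which case $S$ is a punctured disk. The proof below is a three-annulus argument of the kind used in \cite{Si}.

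\begin{theorem}\label{annulus}
There are positive constants $\delta_0$, $\alpha$ and $C$ with the following property. If $S$ is $\delta$-flat, with $\delta\le\delta_0$ and $b\le\delta_0$, then
\begin{equation}\label{eq:decay}
  e(r)\le C\,m(r),\qquad\text{where } m(r)=\delta(a/r)^\alpha+\delta(r/b)^\alpha+r^\alpha .
\end{equation}
Any two tangent planes of $S$ differ by at most $C(\delta+b^\alpha)$. If $a=0$, then $S\cup\{0\}$ is a smooth disk.
\end{theorem}

\begin{proof}
We claim that for some $\lambda\ge4$ and some $\delta_0$,
\begin{equation}\label{eq:three}
  e(r)\le\tfrac12\sup_{[r/\lambda,\,\lambda r]}e+\lambda r\qquad\text{whenever } 2\lambda a\le r\le b/(2\lambda).
\end{equation}
If not, there are counterexamples with $\lambda=n\to\infty$, at radii $r_n$, with $\eps_n:=e(r_n)\to0$. Thus $r_n<\eps_n/n$, and $e<2\eps_n$ on $[r_n/n,nr_n]$. Dilate by $1/r_n$, and rotate so that an optimal plane for $e(r_n)$ is horizontal. Optimal planes at consecutive dyadic scales differ by $O(\eps_n)$. So, over compact subsets of $\RR^2\setminus\{0\}$, the dilated surfaces are graphs of functions $v_n$ with
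\[
  |v_n|/|y|+|\nabla v_n|\le C\eps_n\big(1+\big|\log|y|\big|\big).
\]
Their mean curvatures, and the deviations of the dilated metrics from the Euclidean one, are $O(r_n)=o(\eps_n)$. Hence $v_n/\eps_n$ subconverges smoothly to a harmonic function $v$ on $\RR^2\setminus\{0\}$ with $|v|\le C|y|(1+|\log|y||)$. Such a function is linear. Using the graph of $\eps_nv$ as the plane $P$, we get $e(r_n)=o(\eps_n)$, a contradiction. This proves \eqref{eq:three}.

Choose $\alpha\in(0,1)$ with $\lambda^\alpha\le\frac32$. Suppose first that $a>0$, and let $\Theta=\sup e/m<\infty$. In the range covered by \eqref{eq:three}, we have $e/m\le\frac34\Theta+\lambda$. Outside it, $e/m\le(2\lambda)^\alpha$. Hence $\Theta\le4\lambda$, which is \eqref{eq:decay}. The case $a=0$ follows by letting $a\to0$.

Summing \eqref{eq:decay} over dyadic radii bounds the variation of the tangent plane. If $a=0$, it also shows that the tangent planes converge at the origin. So $S\cup\{0\}$ is a $C^1$ graph near the origin. That graph is a weak solution of the constant mean curvature equation across the origin, and therefore it is smooth.
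\end{proof}

\end{document}
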